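\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\cB}{\mathcal B}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cX}{\mathcal X}
\newcommand{\Mst}{\overline{\mathcal M}}
\newcommand{\Mbar}{\overline M}
\DeclareMathOperator{\covgen}{cov.gen}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\age}{age}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Ext}{Ext}

\begin{document}

\title{Superlinear growth of the covering genus\\ of the moduli space of curves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
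The covering genus of a variety is the least genus of a curve through
its general point. We prove that the covering genus of the moduli space of
curves of large genus $g$ is at least $c\,g^{5/3}$ for an absolute constant
$c>0$. The best earlier bound, due to Farkas, is linear in $g$.
We deduce that for large $g$ every moduli space of pointed curves
of genus $g$ has covering genus exactly $g$.
\end{abstract}

\section{The covering genus}

Let $\Mst_g$ be the stack of stable complex curves of genus $g\ge 4$ and let
$\Mbar_g$ be its coarse moduli space, a projective variety of dimension
$$
n=3g-3.
$$
We write $\pi$ for the universal curve, $\omega$ for its relative dualising
sheaf, $\lambda=\det\pi_*\omega$ for the Hodge class and
$\delta=\sum\delta_i$ for the boundary. The class
$$
\kappa=\pi_*(c_1(\omega)^2)=12\lambda-\delta
$$
is ample, $\lambda$ is semiample and $\omega$ is nef.
The cotangent bundle of $\Mst_g$ is a subsheaf of $\pi_*\omega^{\otimes 2}$
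with determinant $13\lambda-2\delta$ (see \cite{ACG}).

\begin{definition}
The {\bf covering genus} $\covgen(Z)$ of a projective variety $Z$ is the
least integer $q$ such that a general point of $Z$ lies in the image of a
non-constant map from a smooth projective curve of genus $q$.
\end{definition}

Thus $\covgen(Z)=0$ if and only if $Z$ is uniruled. Harris, Mumford and
Eisenbud proved that $\Mbar_g$ is of general type for $g\ge 24$.
We need their result in the following form.

\begin{proposition}[see \cite{HM}, \cite{EH}]\label{pr-HM}
Let $g$ be large and let $\rho:\widetilde M\to\Mbar_g$ be a resolution of
singularities. Then $K_{\widetilde M}-\frac12\rho^*\lambda$ is
$\QQ$-linearly equivalent to an effective $\QQ$-divisor.
\end{proposition}

Indeed, $K_{\Mbar_g}=13\lambda-2\delta-\delta_1$. The class of the
Brill--Noether divisor ($g$ odd) or of the Petri divisor ($g$ even) is a
positive multiple of $a\lambda-\delta_0-\sum_{i\ge1}b_i\delta_i$ with
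$a=6+O(1/g)$ and $b_i\ge 3/2$. Hence $K_{\Mbar_g}-\frac12\lambda$ is effective.
The proposition follows because pluricanonical forms extend to $\widetilde M$
by \cite[Theorem 1]{HM} and a multiple of $\lambda$ has no base points.

The problem of bounding $\covgen(\Mbar_g)$ from below was raised in
\cite[Question 4.4]{F1}, where a logarithmic bound was proposed, and in
\cite[Problem 4.4]{BDELU}. The best result so far was obtained recently by
Farkas, using the work of Bakker and Grushevsky \cite{BG} on the slope
of $\Mbar_g$.

\begin{theorem}[see {\cite[Theorem 1.2]{F2}}]\label{thm-F}
There is a constant $a>0$ such that for all large $g$
$$
\covgen(\Mbar_g)\ge g\Bigl(1-\frac{a}{\log g}\Bigr).
$$
\end{theorem}

The main term comes from a count of parameters. By Arakelov--Parshin rigidity
the members of a covering family, marked at their points of bad reduction,
must have at least $3g-4$ moduli. Such a count cannot give more than a
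linear bound.

In Theorem \ref{thm-main} we show that
$\covgen(\Mbar_g)\ge c\,g^{5/3}$. The proof depends on the number of trivial
summands in the normal bundle of a covering curve. If there are few of them,
then the large volume of $\Mbar_g$ forces the curve to have large degree.
If there are many, then they map the associated fibred surface to a projective
space of large dimension, and Castelnuovo's bound applies. We prove the two
inequalities in \S 2 and estimate their terms in \S 3.

\section{Two inequalities for covering curves}

We use the same setting as \cite[\S 2]{F2}. Put $q=\covgen(\Mbar_g)$.
The Hilbert scheme has countably many components, and replacing a curve by the
normalisation of its image does not increase the genus. Hence there is a smooth
projective family of curves of genus $q$ over a smooth irreducible variety $T$,
with a dominant morphism from its total space to $\Mbar_g$ which maps each
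fibre birationally onto its image. The general curve of genus $g$ has no
automorphisms. So, after shrinking $T$, this morphism lifts to a representable
morphism to $\Mst_g$ from a root stack of the total space, taken along a
divisor which is \'etale over $T$. We call a very general member
$$
f:\cB\longrightarrow\Mst_g
$$
of this family a {\it covering curve}. Here $\cB$ is a smooth orbifold curve
whose coarse space $p:\cB\to B$ has genus $q$. Let $\pi:\cX\to\cB$ be the
induced family. Its very general fibre has simple Jacobian and gonality
greater than $g/2$.

We call an irreducible component $Y$ of a stable curve $C$ {\it moved} by an
automorphism $\sigma$ if $\sigma$ does not restrict to the identity on $Y$,
and we put
$$
w_Y=\deg\omega_C|_Y,\qquad w(\sigma)=\sum_{Y\ \rm moved}w_Y.
$$
Let $\Sigma\subset B$ be the set of orbifold points. The stabiliser of
$b\in\Sigma$ is generated by an automorphism $\sigma_b$, of order $e_b$, of the
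stable curve $C_b$ lying over $b$. We define
$$
d=\deg f^*\kappa>0,\qquad W=\sum_{b\in\Sigma}w(\sigma_b).
$$

Let $\cN$ be the quotient of $f^*T_{\Mst_g}/T_\cB$ by its torsion and let
$N=p_*\cN$. This is a vector bundle of rank $n-1$ on $B$. Since the family
dominates $\Mst_g$, the tangent vectors to $T$ give global sections which
generate $N$ at the generic point.

\begin{lemma}\label{lem-split}
There is a decomposition $N=\cO_B^{\oplus r}\oplus N'$ such that
$H^0(N'^\vee)=0$ and $\deg Q\ge\rank Q$ for every quotient bundle $Q$ of $N'$.
\end{lemma}

\begin{proof}
A non-zero map $N\to\cO_B$ is non-zero on some global section and therefore
splits. Repeating this we obtain a decomposition with $H^0(N'^\vee)=0$.
A quotient $Q$ of $N'$ of rank $k$ is generically generated by global sections,
so $Q^\vee$ is a subsheaf of $\cO_B^{\oplus k}$ of colength $\deg Q$.
As $H^0(Q^\vee)=0$, this colength is at least $k$.
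\end{proof}

The first inequality is useful when $r$ is small. Counting sections along a
subvariety with positive normal bundle is a classical method
(see \cite{Ha}, \cite{Bo}). The number $\alpha$ below controls the trivial
directions.

\begin{theorem}\label{thm-vol}
Assume that there are a point $x$ in the image of $f$ and a number $\alpha>0$
such that $\mult_xF\le\alpha m$ for all $m\ge1$ and all non-zero
$F\in H^0(\Mst_g,m\kappa)$. Then
$$
\kappa^n\le n\,2^n\,d^{\,n-r}\alpha^r.
$$
\end{theorem}

\begin{proof}
We take $m$ sufficiently divisible, so that $m\kappa$ descends to $\Mbar_g$.
Then $f^*(m\kappa)=p^*L$ for a line bundle $L$ of degree $md$ on $B$.
We filter $H^0(\Mst_g,m\kappa)$ by the multiplicity $j$ at the generic point
of $f(\cB)$. By semicontinuity $j\le\alpha m$.

A section with generic multiplicity at least $j$ has multiplicity at least $j$
at every point of $f(\cB)$. Its $j$-jet is therefore a regular section of
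$p^*L\otimes\Sym^jf^*\Omega_{\Mst_g}$. It lies in the subbundle
$p^*L\otimes\Sym^j\cN^\vee$, because it does so generically. The map
$p^*N\to\cN$ is generically an isomorphism, so that $\cN^\vee\subset p^*N^\vee$.
Hence the $j$-th graded piece of the filtration embeds in
$$
H^0(B,L\otimes\Sym^jN^\vee)=
\bigoplus_{i\le j}H^0(B,L\otimes\Sym^iN'^\vee)\otimes\Sym^{j-i}\CC^r.
$$

By Lemma \ref{lem-split} all Harder--Narasimhan slopes of $N'^\vee$ are at
most $-1$. We are in characteristic zero, so those of
$E_i=L\otimes\Sym^iN'^\vee$ are at most $md-i$. Thus $H^0(E_i)=0$ for $i>md$.
Moreover no non-zero section of $E_i$ vanishes at $md+1$ points, whence
$h^0(E_i)\le(md+1)\rank E_i$. With $k=\rank N'=n-1-r$ we obtain
$$
h^0(\Mst_g,m\kappa)\le(md+1)\binom{md+k}{k}\binom{\lfloor\alpha m\rfloor+r}{r}.
$$
Dividing by $m^n$ and letting $m\to\infty$ gives
$\kappa^n/n!\le d^{\,k+1}\alpha^r/(k!\,r!)$. Finally
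$n!/(k!\,r!)=n\binom{n-1}{r}\le n2^n$.
\end{proof}

The second inequality is useful when $r$ is large.

\begin{theorem}\label{thm-cast}
If $r\ge10$, then
$$
2(q-1)(r-3)^2\le(8d+4W)^2.
$$
\end{theorem}

\begin{proof}
We have inclusions
$\cN^\vee\subset f^*\Omega_{\Mst_g}\subset\pi_*\omega^{\otimes2}$.
Hence $V=H^0(B,N^\vee)$ is an $r$-dimensional space of rational sections of
$\omega^{\otimes 2}$ on $\cX$. They are regular outside the fibres over
$\Sigma$. Since $V\otimes\cO_B$ is a direct summand of $N^\vee$, the space $V$
restricts injectively to the general fibre.

We first determine the poles. Near $b\in\Sigma$ the orbifold $\cB$ is the
quotient of a disc with coordinate $s$ by a cyclic group of order $e=e_b$.
Choose a local frame $v_i$ of $\cN$ consisting of eigenvectors. Then $N$ has a
frame $s^{a_i}v_i$ with $0\le a_i<e$. So on the stable family over the disc an
element of $V$ is an invariant section of $\omega^{\otimes2}$ whose order along
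each component $Y$ of $C_b$ is greater than $-e$. If $Y$ is not moved by
$\sigma_b$, then $\omega^{\otimes2}$ has an invariant generator near a general
point of $Y$. The order along $Y$ is then divisible by $e$, and hence
non-negative. Thus poles occur only along moved components, and they have
order less than $e$.

Let $X$ be a resolution of the coarse space of $\cX$ on which $V$ defines a
morphism $\varphi:X\to\PP^{r-1}$. We put $H=\varphi^*\cO(1)$ and $\Delta=H^2$,
and we denote by $C$ a general fibre of $X\to B$. The class $\omega$ gives a
nef $\QQ$-divisor on $X$ with $\omega^2=d$. It has degree zero on the
exceptional curves. The reduced union of the moved components over $b$ is a
divisor on $\cX$ of $\omega$-degree $w(\sigma_b)/e_b$. Since $H$ is the moving
part of our linear system, it follows that
$$
H\cdot\omega\le 2d+W.
$$
Write $H\cdot C=a(2g-2)$, so that $0<a\le2$. The class $H-a\omega$ is orthogonal
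to $C$, and the Hodge index theorem gives $(H-a\omega)^2\le0$. Therefore
\begin{equation}\label{eq-Delta}
\Delta\le 2a\,H\cdot\omega\le 8d+4W.
\end{equation}

Next we show that $\varphi$ is birational on $C$. We may take $C$ very general.
The curve $\varphi(C)$ spans $\PP^{r-1}$, so its degree is at least $r-1$.
If $\varphi|_C$ were not birational, then $\varphi(C)$ would be rational because
the Jacobian of $C$ is simple. The gonality of $C$ would then be at most
$(4g-4)/(r-1)<g/2$, a contradiction.

As $B\to\Mbar_g$ is generically injective, the curve $\varphi(C_b)$ determines
$b$ for general $b$. In particular $\varphi(X)$ is a surface. Let $S$ be a
resolution of it. After blowing up $X$ we obtain a morphism $\psi:X\to S$, of
degree $\nu$ say. A non-degenerate surface in $\PP^{r-1}$ has degree at least
$r-2$, so
\begin{equation}\label{eq-nu}
\nu\le\Delta/(r-2).
\end{equation}
There are now two cases.

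Assume that $H^1(S,\cO_S)=0$. Then the images under $\psi_*$ of the fibres of
$X\to B$ are linearly equivalent. They define a morphism from $B$ to the
projective space $|\psi_*C|$ which is birational onto its image. The divisors
through a general point of $S$ form a hyperplane whose pullback to $B$ has
degree $\nu$. So $B$ is birational to a projective curve of degree $\nu$, and
by (\ref{eq-nu})
$$
q\le\frac{\nu^2}2\le\frac{\Delta^2}{2(r-2)^2}.
$$

Assume that $H^1(S,\cO_S)\ne0$. By Torelli's theorem only countably many curves
of genus $g$ have a Jacobian isogenous to an abelian subvariety of the Albanese
variety of $S$. The very general $C_b$ has simple Jacobian and is not one of
them. Hence the Albanese map contracts the curves $\psi(C_b)$. Its image is
then a curve, and the $\psi(C_b)$ are components of its fibres. A general point
of $S$ lies on only one such component, and this component determines $b$.
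Since $\psi$ is birational on $C_b$, we conclude that $\nu=1$.
A general $\Gamma\in|H|$ is thus birational to a hyperplane section of
$\varphi(X)$, which is an irreducible non-degenerate curve of degree $\Delta$
in $\PP^{r-2}$. It covers $B$ with degree $H\cdot C\ge r-1$. The Hurwitz formula
and Castelnuovo's bound (see \cite[Ch.~III, \S2]{ACGH}) give
$$
(r-1)(q-1)\le g(\Gamma)\le\frac{\Delta^2}{2(r-3)}.
$$

In both cases $2(q-1)(r-3)^2\le\Delta^2$, and the theorem follows from
(\ref{eq-Delta}).
\end{proof}

\section{New bounds in large genus}

{\bf 3.1 The moduli space of unpointed curves.}
\smallskip

From now on $g$ is sufficiently large, and $c$, $c_i$, $A$, $A_i$ denote
positive absolute constants.

\begin{theorem}\label{thm-main}
There is a constant $c>0$ such that for all sufficiently large~$g$
$$
\covgen(\Mbar_g)\ge c\,g^{5/3}.
$$
\end{theorem}

To apply the results of \S2 we need three estimates. The first one is known.
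The Weil--Petersson volume of the moduli space is $V_g=(2\pi^2\kappa)^n/n!$.
Mirzakhani and Zograf \cite[Theorem 1.2]{MZ} proved that
$$
V_g\sim c_0\,(2g-3)!\,(4\pi^2)^{2g-3}g^{-1/2}.
$$
By Stirling's formula this implies
\begin{equation}\label{eq-vol}
(\kappa^n)^{1/n}\ge c_1\,g^{5/3}.
\end{equation}
The lower bound of Schumacher and Trapani \cite{ST} would also be enough here.
The other two estimates are proved in \S3.2 and \S3.3.

\begin{proposition}\label{pr-mult}
There is a non-empty subset $U\subset M_g$, open in the classical topology,
such that $\mult_xF\le g^Am$ for all $x\in U$, all $m\ge1$ and all non-zero
$F\in H^0(\Mst_g,m\kappa)$.
\end{proposition}

\begin{proposition}\label{pr-orb}
A covering curve satisfies $q\ge2$, $d\le48q$ and $W\le A_0q$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm-main}]
The members of the covering family which meet $U$ form a non-empty open subset
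of $T$ in the classical topology. This subset contains very general points, so
we can choose a covering curve which meets $U$. Let $r$ be as in
Lemma \ref{lem-split}.

If $r\le g/\log g$, we apply Theorem \ref{thm-vol} with $\alpha=g^A$.
Then $\alpha^r\le e^{Ag}$ and
$$
\kappa^n\le n\,2^ne^{Ag}\max(d,1)^n.
$$
By (\ref{eq-vol}) we have $d\ge c_2g^{5/3}$, and hence $q\ge c_2g^{5/3}/48$.

If $r>g/\log g$, then Theorem \ref{thm-cast} and Proposition \ref{pr-orb} give
$$
q(r-3)^2\le2(q-1)(r-3)^2\le(384+4A_0)^2q^2.
$$
Thus $q\ge c_3\,g^2/(\log g)^2$, which exceeds $g^{5/3}$ for large $g$.
\end{proof}
\medskip

\noindent
{\bf 3.2 Multiplicities of Teichm\"uller modular forms.}
\smallskip

We prove Proposition \ref{pr-mult} by considering a point where the norm of $F$
is maximal. This device is familiar from the theory of Siegel modular forms
(see \cite{PY}). Plumbing discs were used to bound orders of vanishing along
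$\delta$ in \cite[\S3]{BG}. We also need the following theorem of Rafi and Tao.

\begin{theorem}[see \cite{RT}]\label{thm-RT}
There are absolute constants $\varepsilon_0$ and $A_1$ with the following
property. For $\varepsilon\le\varepsilon_0$ the set of surfaces in $M_g$ with
hyperbolic systole at least $\varepsilon$ has diameter at most
$A_1\log(g/\varepsilon)$ in the Teichm\"uller metric.
\end{theorem}

\begin{proof}[Proof of Proposition \ref{pr-mult}]
We regard $F$ as a section of $12m\lambda$ which vanishes to order at least $m$
along $\delta$. On Teichm\"uller space we write
$F=\phi\cdot(\omega_1\wedge\dots\wedge\omega_g)^{\otimes12m}$, where the
$\omega_i$ are the normalised differentials and $\phi$ is holomorphic.
If $P$ is the imaginary part of the period matrix, then
$$
\|F\|=|\phi|\,(\det P)^{6m}
$$
is a function on $M_g$. The Hodge metric has logarithmic growth, so $\|F\|$
tends to zero at the boundary. It therefore attains its maximum at some
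point $y$.

Consider a holomorphic map from the unit disc to Teichm\"uller space which
sends a point $z_0$ to a point over $y$. For each real vector $v\ne0$ the
function ${}^tvPv$ is positive and harmonic on the disc. Harnack's inequality
gives $P(z_0)\le e^{\varrho(z,z_0)}P(z)$, where $\varrho$ is the hyperbolic
distance of curvature $-1$. By the choice of $y$ we obtain
\begin{equation}\label{eq-harnack}
|\phi(z)|\le|\phi(z_0)|\,e^{6mg\,\varrho(z,z_0)},\qquad\phi(z_0)\ne0.
\end{equation}
We use this inequality twice.

First we show that $y$ has no very short geodesic. A simple closed geodesic of
length $\ell$ has a collar $\{e^{-2\pi h}<|u|<1\}$ with $h\ge\pi/\ell-1$
(see \cite[Ch.~4]{Bu}). Suppose that $h\ge1$. Plumbing along this collar gives a
family of stable curves over the disc $|t|<1$. It is singular only at $t=0$, and
its fibre at $t_0=e^{-2\pi h}$ is $y$. We choose the marking so that the
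geodesic is an $a$-cycle or is homologous to zero. Then the $\omega_i$ extend
to a frame of $\pi_*\omega$ over the whole disc (see \cite[Ch.~III]{Fay}).
So $\phi$ is a holomorphic function of $t$ with a zero of order at least $m$
at $0$. Put $t=e^{2\pi i\tau}$. Every point of the circle $|t|=e^{-\pi h}$ has a
lift to the upper half plane at distance at most $\frac1{2h}+\log2<2$ from
$\tau_0=ih$. The Schwarz lemma and (\ref{eq-harnack}) give
$$
|\phi(t_0)|\le e^{-\pi hm}\max_{|t|=e^{-\pi h}}|\phi(t)|
\le e^{-\pi hm+12mg}\,|\phi(t_0)|.
$$
Hence $h\le4g$, and the systole of $y$ is at least $\pi/(4g+1)>1/(2g)$.

Let $U$ be the set of surfaces with systole greater than $1/(2g)$. It is open,
it does not depend on $F$, and it contains $y$. Let $x\in U$. We may assume that
$x\ne y$. By Theorem \ref{thm-RT} there is a Teichm\"uller map from $x$ to $y$
of dilatation $K\le g^{A_2}$. The associated Teichm\"uller disc sends $0$ to $x$
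and $z_0=(K-1)/(K+1)$ to $y$. On this disc $\phi$ has a zero of order
$j\ge\mult_xF$ at the origin. Put $R=(1+z_0)/2$. For $|z|=R$ we have
$$
\varrho(z,z_0)\le\varrho(z,0)+\varrho(0,z_0)\le\log(4K)+\log K=2\log(2K).
$$
The Schwarz lemma and (\ref{eq-harnack}) now give
$j\log(R/z_0)\le12mg\log(2K)$. Since $\log(R/z_0)\ge R-z_0=1/(K+1)$, we find
$$
\mult_xF\le12\,mg\,(K+1)\log(2K)\le g^Am.
\qedhere
$$
\end{proof}
\medskip

\noindent
{\bf 3.3 The contribution of the orbifold points.}
\smallskip

If a linear map of finite order has eigenvalues $e^{2\pi ia_j}$ with
$0\le a_j<1$, then we call the $a_j$ its exponents and $\sum a_j$ its
{\it age}. The age is additive in exact sequences. A map which cyclically
permutes $l$ summands of dimension $v$ has age at least $v(l-1)/2$.
For an automorphism $\sigma$ of a stable curve $C$ we write $\age(\sigma)$ for
its age on the tangent space $\Ext^1(\Omega_C,\cO_C)$ of $\Mst_g$.

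For smooth curves the next lemma follows from \cite[Proposition 3.1]{F2},
and the estimate of the eigenspaces in part (a) of the proof is taken from there.

\begin{lemma}\label{lem-age}
Every automorphism $\sigma$ of a stable curve $C$ of genus $g\ge4$ satisfies
$w(\sigma)\le A_3\age(\sigma)$.
\end{lemma}

\begin{proof}
For a component $Y$ let $\widetilde Y$ be its normalisation, $h$ the genus of
$\widetilde Y$, and $D\subset\widetilde Y$ the preimage of the nodes of $C$.
Then $w_Y=2h-2+\deg D$. The space $T_Y=H^1(\widetilde Y,T_{\widetilde Y}(-D))$
has dimension $3h-3+\deg D\ge w_Y-1$. There is an equivariant exact sequence
$$
0\to\bigoplus_YT_Y\to\Ext^1(\Omega_C,\cO_C)\to\bigoplus_{x\ \rm node}L_x\to0,
$$
where $L_x$ is the tensor product of the tangent lines of the two branches
at $x$. A hyperbolic orbifold has Euler characteristic at most $-1/42$, so an
automorphism of $(\widetilde Y,D)$ has order at most $42w_Y$.
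We divide the moved components into three classes, and for each class we bound
$\sum w_Y$ by a constant times $\age(\sigma)$.

(a) {\it Components with $w_Y\ge3$.} An orbit of $l\ge2$ such components
contributes at least $(w_Y-1)(l-1)/2\ge lw_Y/8$ to the age.
Now let $\sigma$ preserve $Y$ and act on it with order $o\ge2$. The dual of
$T_Y$ is $H^0(2K_{\widetilde Y}+D)$, and the divisor $2K_{\widetilde Y}+D$ has
degree $u=4h-4+\deg D\le2w_Y$. An eigenspace of dimension $v$ contains a
non-zero section which vanishes at $v-1$ general points, and hence on their
orbits. Therefore $v\le1+u/o$.

We count the exponents on $T_Y$ which are smaller than $1/400$. If $o\le400$,
then these are zero and there are at most $1+u/2$ of them. If $o>400$, then they
take at most $o/200$ values, so there are at most $(o+u)/200\le w_Y/2$ of them.
In both cases at least $w_Y/2-1\ge w_Y/6$ exponents remain. Thus $Y$
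contributes at least $w_Y/2400$ to the age.

(b) {\it Components with $w_Y\le2$ which contain a node not fixed by $\sigma$.}
An orbit of $l\ge2$ nodes contributes at least $l/4$ to the age, and each node
lies on at most two components. So here $\sum w_Y\le16\age(\sigma)$.

(c) {\it Components with $w_Y\le2$ all of whose nodes are fixed.}
Such a component is preserved by $\sigma$, since otherwise
$C=Y\cup\sigma(Y)$ and $g\le3$. We mark on $Y$ the points where it meets the
other components. Then $Y$ is a stable pointed curve with a non-trivial
automorphism, so it has arithmetic genus one and one or two marked points.

If there are two marked points, then $\sigma$ acts non-trivially on the
deformation space of $Y$, because the general point of $\Mst_{1,2}$ has no
automorphisms. These deformation spaces are independent subspaces of
$\Ext^1(\Omega_C,\cO_C)$, and each contributes at least $1/84$ to the age.

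If there is one marked point, then $Y$ is an elliptic tail. It is attached at a
node $x$ to a component $Y'$ which is not an elliptic tail. If $Y'$ is not
moved, then $\sigma$ acts non-trivially on $L_x$, which contributes at least
$1/42$. If $Y'$ is moved, then it has already been counted, and it carries at
most $w_{Y'}+2\le3w_{Y'}$ tails. This proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pr-orb}]
We write $\lambda_B=\deg f^*\lambda$ and $\delta_B=\deg f^*\delta\ge0$, so that
$0<d=12\lambda_B-\delta_B$. After shrinking $T$ the covering family maps to a
resolution $\widetilde M$ of $\Mbar_g$. The normal sheaf of $B\to\widetilde M$
is generically generated by global sections, so
$K_{\widetilde M}\cdot B\le2q-2$. Proposition \ref{pr-HM} gives
$0<\lambda_B/2\le2q-2$. Hence
\begin{equation}\label{eq-deg}
q\ge2,\qquad d\le48q,\qquad\delta_B\le48q.
\end{equation}

We now argue as in \cite[Proposition 2.8]{F2}. For a suitable choice of the
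generators $\sigma_b$ we have
$$
\deg p_*f^*T_{\Mst_g}=-13\lambda_B+2\delta_B-\sum_{b\in\Sigma}\age(\sigma_b).
$$
This bundle contains $p_*T_\cB=T_B(-\Sigma)$. The quotient is an extension of
$N$ by a torsion sheaf and so has non-negative degree. Therefore
\begin{equation}\label{eq-age}
\sum_{b\in\Sigma}\age(\sigma_b)\le2q-2+\#\Sigma+2\delta_B.
\end{equation}

Consider a point $b\in\Sigma$ with $\age(\sigma_b)<2$. By Lemma \ref{lem-age}
we have $w(\sigma_b)<2A_3$. So $\sigma_b$ moves a bounded number of components,
each with bounded $w_Y$, and its order $e_b$ is at most an absolute constant
$A_4$. Since $w(\sigma_b)<2g-2$, some component of $C_b$ is not moved.
Thus $C_b$ is singular, and $b$ contributes at least $1/e_b\ge1/A_4$ to
$\delta_B$. It follows that
$$
\#\Sigma\le\frac12\sum_{b\in\Sigma}\age(\sigma_b)+A_4\delta_B.
$$
Together with (\ref{eq-age}) this gives
$\sum\age(\sigma_b)\le4q+(2A_4+4)\delta_B$. The bound $W\le A_0q$ now follows
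from (\ref{eq-deg}) and Lemma \ref{lem-age}.
\end{proof}

This completes the proof of Theorem \ref{thm-main}.
\medskip

\noindent
{\bf 3.4 Moduli spaces of pointed curves.}
\smallskip

Theorem \ref{thm-main} shows in particular that $\covgen(\Mbar_g)>g$ for large
$g$, which does not follow from Theorem \ref{thm-F}. This determines the
covering genus in the presence of marked points.

\begin{theorem}
For all sufficiently large $g$ and all $k\ge1$ we have
$\covgen(\Mbar_{g,k})=g$.
\end{theorem}

\begin{proof}
Moving one of the marked points gives a covering family of curves of genus $g$.
Conversely, take a covering family of curves of genus $q\le g$. By
Theorem \ref{thm-main} its general member is contracted by the map to
$\Mbar_g$. It therefore admits a non-constant map to $C^k$, where $C$ is a
smooth curve of genus $g$. Hence it dominates $C$, and $q\ge g$.
\end{proof}

\noindent
{\bf Remark 1.} In terms of fibred surfaces, Theorem \ref{thm-main} says the
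following. If a very general curve of large genus $g$ is a fibre of a
non-isotrivial fibration $X\to B$, then $B$ has genus at least $c\,g^{5/3}$.
No assumption is made on the singular fibres.
\smallskip

\noindent
{\bf Remark 2.} The exponent $5/3$ comes from (\ref{eq-vol}), and we do not
claim that it is optimal. If a fixed positive proportion of the bundle $N$ is
trivial, then Theorem \ref{thm-cast} and Proposition \ref{pr-orb} give a lower
bound for $q$ of order $g^2$.

\end{document}
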